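\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\setlist[enumerate]{nosep,label=(\roman*),font=\normalfont,leftmargin=3em}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{passage}[theorem]{}
\theoremstyle{remark}
\newtheorem{question}[maintheorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
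\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\fM}{\mathfrak M}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
\DeclareMathOperator{\Ho}{H}\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spl}{Spl}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\cone}{cone}
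\newcommand{\At}{\mathrm{At}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Db}{\mathbf D^{\mathrm b}}

\title{Deforming noncommutative K3 surfaces to commutative ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the question whether every noncommutative K3 surface is a deformation of the derived category of a K3 surface. We show that the answer is positive as soon as the category has a single projective moduli space of positive dimension, for a primitive class. No embedding into the derived category of a variety is assumed. Along the way we compute the cohomology ring of such a moduli space and show that its polarized deformations carry the category with them.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this article is the kind of category from which hyperk\"ahler varieties are built.\footnote{We work over $\CC$. Categories are idempotent complete pretriangulated dg categories, and functors and natural transformations are understood as bimodules and their morphisms.}
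Beauville's two series \cite{Bea} start from a K3 surface or an abelian surface, and their derived categories are studied by transport from that surface. Ploog \cite{Plo} lifts equivalences to Hilbert schemes of points, and Magni \cite{Mag} constructs equivalences between generalized Kummer varieties of dual abelian surfaces. Deforming kernels of this kind has led to proofs of the D-equivalence conjecture for both series \cite{MSYZ,DWZ}.

A general projective deformation of one of these varieties no longer comes from a surface. The place of the surface is taken by a category, such as the Kuznetsov component of a cubic fourfold; see \cite{MS,Pert} for surveys. A \emph{noncommutative K3 surface} is a smooth and proper category $\cC$ whose Serre functor is $[2]$ and whose Hochschild cohomology has Poincar\'e polynomial $1+22t^2+t^4$. Two of them are \emph{deformation equivalent} if they are joined by a chain of smooth and proper families over irreducible varieties, all of whose closed fibers are noncommutative K3 surfaces.

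Kodaira proved that K3 surfaces form one deformation class. It is a basic question, cf.\ \cite{MS}, whether the same is true for noncommutative ones. For the categories attached to cubic fourfolds and Gushel--Mukai fourfolds one finds a K3 surface in the family by the projective geometry of special members \cite{Kuz,KP}, and the theory of their moduli spaces takes such a specialization as an input, cf.\ \cite{BLMNPS}. In the opposite direction, Markman and Mehrotra \cite{MM} start with a K3 surface and deform its derived category. We are not aware of an earlier result that applies to an abstractly given category. We answer the question for all categories which have a moduli space in the following sense.

\begin{definition*}
A \emph{moduli space} for $\cC$ is a connected smooth projective variety $M$ with a family $\cE=(E_x)_{x\in M}$ of objects of $\cC$, twisted by a Brauer class $\alpha$, such that:
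\begin{enumerate}[label=(M\arabic*)]
\item $\Ext^{<0}(E_x,E_y)=0$ for all $x,y$, and $\Hom(E_x,E_y)$ is $\CC$ for $x=y$ and $0$ otherwise;
\item the Kodaira--Spencer maps $T_xM\to\Ext^1(E_x,E_x)$ are bijective;
\item $\alpha$ is topologically trivial, i.e.\ there is an $\alpha$-twisted topological line bundle.
\end{enumerate}
\end{definition*}

Conditions (M1) and (M2) hold for every projective component of a moduli space of Bridgeland stable objects. Condition (M3) expresses that the class of $E_x$ is primitive. Indeed, suppose that $\cC$ is admissible in the derived category of a smooth projective variety and that $[E_x]$ is primitive in topological K-theory modulo torsion. The Euler form is unimodular, so some class $w$ has $\chi(w,E_x)=1$, and the determinant of $\RHom(w,\cE)$ is a line bundle as required.

\begin{maintheorem}\label{main}
Let $\cC$ be a noncommutative K3 surface which has a moduli space of positive dimension. Then $\cC$ is deformation equivalent to $\Db(S)$ for a projective K3 surface $S$.
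\end{maintheorem}

When the moduli space is a surface, this is Mukai's argument \cite{Muk}. In general we deform $\cC$ until it acquires a smaller moduli space. Since no stability condition is available on the deformed categories, everything has to be extracted from the geometry of $M$. We begin with its cohomology.

\begin{maintheorem}[Theorem~\ref{universal}]\label{main2}
A moduli space $M$ of dimension $2n\geq4$ has the same complex cohomology ring, Hodge numbers and Chern numbers as the Hilbert scheme $S^{[n]}$ of a K3 surface.
\end{maintheorem}

The proof combines Markman's formula for the diagonal \cite{Mar02} with the observation that contraction with the Poisson bivector acts on tautological classes by a universal operator of second order. Operators of this shape are familiar from other tautological rings, cf.\ \cite{Pol,HMMS}.

\begin{maintheorem}[Theorem~\ref{deform}]\label{main3}
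For every ample class $h$ on such an $M$, the pair $(\cC,M)$ lies in an algebraic family which dominates the component of $(M,h)$ in the moduli of polarized varieties.
\end{maintheorem}

The idea of recovering the category from a (co)monad on $M$ and deforming the latter is that of \cite{MM}; see also \cite{Add}. In our setting the obstruction is a single class in $\Ho^2(M,\cO_M)$, which is killed by a trace.

Theorem~\ref{main2} and a vanishing theorem of Verbitsky then show that some member of this family contains an extremal rational curve of square $-2$. Beilinson's resolution attaches objects of the category to this curve, and bend-and-break proves that they are simple (\S\ref{sec:curves}). One of them is a spherical object $F$ (\S\ref{sec:wall}). In \S\ref{sec:descent} we show that cones of maps $F\to E_x$ form a moduli space of dimension $2n-2$. On an actual K3 surface this is the Brill--Noether picture of Markman and Yoshioka \cite{Mar01,Yos}.

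Our argument needs one moduli space to start from, and says nothing about a category that has none. It also uses spherical objects, so it leaves open the analogue for Kummer type.

\begin{question}
Does Theorem~\ref{main} hold with abelian surfaces in place of K3 surfaces?
\end{question}

\section{Preliminaries on moduli spaces}

In this section we fix notation and treat the case of surfaces. Throughout, $\cC$ is a noncommutative K3 surface. A family over $Z$ is an object of $\cC\otimes\Perf(Z)$. For two families, $\RHom(\cF,\cG)$ denotes the perfect complex on $Z$ obtained by taking morphisms in $\cC$.

\begin{passage}[Traces]
Fix an isomorphism of the Serre functor with $[2]$. It provides cyclic traces $\tr\colon\RHom(\cF,\cF)\to\cO_Z[-2]$ which induce Serre duality. The commutative algebra $\HH^*=\HH^*(\cC)$ acts centrally on all families, and we write $x\in\HH^*$ also for the induced endomorphism. By Serre duality for bimodules, the product $\HH^2\times\HH^2\to\HH^4$ is perfect.

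The Mukai pairing on Hochschild homology is nondegenerate \cite{Shk}. It is induced by the functor $\RHom$, on which $\HH^*$ acts in the same way through either argument, so it is $\HH^*$-balanced. Identifying the dual of Hochschild homology with $\HH^*$ by the trace, we can therefore write it as a tensor
\[
 \sum_\mu x_\mu\otimes x^\mu=1\otimes\omega+\omega\otimes1+\sum_i e_i\otimes e_i .
\]
Here $\omega$ spans $\HH^4$, and $(e_i)$ is an orthonormal basis for the form on $\HH^2$ defined by $xy=(x,y)\omega$.

Let $V,W$ be vector bundles on $Z$, let $f\in\Ext^*(\cF,\cF\otimes V)$, and let $g\in\Ext^*(\cG,\cG\otimes W)$. With the Koszul sign rule, the \emph{Cardy formula} reads
\begin{equation}\label{cardy}
 \Tr\bigl(\varphi\mapsto g\varphi f\bigm|\RHom(\cF,\cG)\bigr)=\sum_\mu\tr(x_\mu f)\tr(x^\mu g)
 \quad\text{in }\Ho^*(Z,V\otimes W).
\end{equation}
See \cite{Shk,PV}. The formula is the functoriality and K\"unneth formula of Hochschild homology applied to $\RHom$, so it holds over any base $Z$.
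\end{passage}

\begin{passage}[Simple objects]\label{spl}
We call $E$ \emph{simple} if $\End(E)=\CC$ and $\Ext^{<0}(E,E)=0$. This is an open condition, and simple objects form a $\mathbb G_m$-gerbe over an algebraic space $\Spl$, locally of finite type and possibly non-separated \cite{TV}. For a deformation of $E$ over an Artin ring, $\Hom$ is free of rank one, and so is $\Ext^2$ by duality. Hence $\Ext^1$ is free and commutes with base change, and $\Spl$ is smooth by $T^1$-lifting.

By (M1) and (M2), a moduli space $M$ is an open subspace of $\Spl$. So for a family over $Z$, the points whose fiber lies in $M$ form an open set, which has a classifying morphism to $M$. Serre duality makes $T_M$ symplectic, and we write $\dim M=2n$.
\end{passage}

\begin{passage}[The complex $K$]\label{K}
Put $K=\RHom(\mathrm{pr}_1^*\cE,\mathrm{pr}_2^*\cE)$. It is represented by a complex of twisted vector bundles on $M\times M$ in degrees $0,1,2$, and has rank $2-2n$. Away from the diagonal $\Delta$ it is a vector bundle placed in degree one. The sheaf $\cH^2(K)$ is locally cyclic, and its restriction to $\Delta$ is a line bundle. By (M2) and Serre duality, the entries of the last differential generate $I_\Delta/I_\Delta^2$. So $\cH^2(K)$ is itself a line bundle on $\Delta$. The same holds for $K^\vee[-2]$, which is $K$ with the factors exchanged.
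\end{passage}

\begin{proposition}\label{surface}
Theorem~\ref{main} holds if $\cC$ has a moduli space $M$ of dimension two.
\end{proposition}

\begin{proof}
Now $K$ has length two and is exact outside codimension two, so $K[2]$ is a line bundle on $\Delta$. Hence the functor $\Perf(M,\alpha^{-1})\to\cC$ with kernel $\cE$ is fully faithful. Its image is admissible, and is a direct factor because the Serre functor is a shift. Since $\HH^0=\CC$, the functor is an equivalence. The surface $M$ is symplectic and $\HH^1=0$, so it is a K3 surface.

Represent $\alpha$ by a class $b\in\Ho^2(M,\ZZ)$ modulo some integer $r$. The corresponding $\mu_r$-gerbe extends over an \'etale neighborhood of $M$ in a moduli stack of polarized K3 surfaces. Infinitely many Noether--Lefschetz divisors make a class congruent to $b$ algebraic. One of them meets the neighborhood, and there the Brauer class vanishes.
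\end{proof}

\begin{situation}\label{sit}
From now on $M$ is a moduli space with $n\geq2$, and $N=2n-2$. Fix $o\in M$. The line bundle $\det\RHom(E_o,\cE)$ has weight $-N$ on the gerbe of objects. Adding a trivialization of it defines a $\mu_N$-gerbe $\fM\to M$ on which $\cE$ is an untwisted family. We compute characteristic classes on $\fM$, which has the same rational and Hodge cohomology as $M$. By construction
\[
 c_1(\RHom(E_o,\cE))=0 .
\]
\end{situation}

\begin{passage}[The diagonal]
Markman's lemma \cite[Lem.~4]{Mar02} concerns a three-term complex of vector bundles of rank $2-2n$, whose first differential is injective, and such that it and its dual have as last cohomology sheaf a line bundle on a smooth subvariety of codimension $2n$. It identifies the class of that subvariety with a Chern class. The proof is a computation on the blow-up, and applies with rational coefficients on a gerbe. By \ref{K} we obtain
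\begin{equation}\label{diag}
 [\Delta]=c_{2n}(-K).
\end{equation}
\end{passage}

\section{Tautological classes}

In this section we prove Theorem~\ref{main2}. We identify $\Ho^*(M,\CC)$ with $\bigoplus\Ho^q(M,\Omega^p)$, with the usual powers of $2\pi i$.

\begin{passage}
Let $\cA=\RHom(\cE,\cE)$, an algebra in $\Db(M)$, and let $\At\in\Ho^1(M,\Omega\otimes\cA)$ be the Atiyah class of $\cE$ along $\fM$. For homogeneous $x\in\HH^*$ define
\[
 g_k(x)=\tr(x\,\At^k)\in\Ho^{k+|x|-2}(M,\Omega^k).
\]
Then $\sigma=g_2(1)$ is a symplectic form. We put $\tau=g_0(\omega)\in\Ho^2(M,\cO)$ and define $z\in\HH^2$ by $g_0(x)=(x,z)$ for $x\in\HH^2$. The Cardy formula gives
\begin{equation}\label{chK}
 \ch(K)=\sum_{k,l,\mu}\frac{(-1)^k}{k!\,l!}\,g_k(x_\mu)\boxtimes g_l(x^\mu).
\end{equation}
Restricting to $\{o\}\times M$, we find $(z,z)=-N$ and $g_1(z)=0$.

By Witt's theorem, the triple $(\HH^*,\omega,z)$ depends up to isomorphism only on $n$. We call a formula \emph{universal} if it depends only on this triple.
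\end{passage}

\begin{proposition}\label{contraction}
Let $\Lambda\colon\Ho^q(\Omega^p)\to\Ho^q(\Omega^{p-2})$ be contraction with $\sigma^{-1}$. Then $\Lambda$ sends each monomial in the classes $g_k(x)$ to a universal polynomial in these classes.
\end{proposition}

\begin{proof}
View $\At$ as a morphism $\iota\colon T_M[-1]\to\cA$. By (M2) and $\tr(z)\neq0$, we have an isomorphism
\begin{equation}\label{split}
 (1,\iota,z)\colon\cO\oplus T_M[-1]\oplus\cO[-2]\xrightarrow{\ \sim\ }\cA .
\end{equation}
Consider the perfect pairing $(a,b)\mapsto\tr(ab)$ on $\cA$. The middle summand is orthogonal to the first one for degree reasons, and to the last one because $g_1(z)=0$. On the middle summand the pairing is a fixed multiple of $\sigma$. On the outer summands it has entries $\tr(1)=0$, $\tr(z)=-N$ and $\tr(z^2)=-N\tau$. So the copairing $c\colon\cO\to\cA\otimes\cA[2]$ satisfies, up to a fixed nonzero constant on the left,
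\begin{equation}\label{copair}
 (\iota\otimes\iota)(\sigma^{-1})=c+\tfrac1N\,(1\otimes z+z\otimes1-\tau\cdot1\otimes1).
\end{equation}

To apply $\Lambda$ to a monomial, one sums over all pairs of factors $\At$ in it and replaces the pair by \eqref{copair}. Since $z$ is central, the terms other than $c$ give monomials again. Write $c=c'\otimes c''$, and let $X,Y$ be expressions of the form $x\At^k$. If the two factors lie in different traces, cyclicity reduces us to
\[
 \tr(Xc')\tr(c''Y)=\tr(XY).
\]
If they lie in the same trace, we are reduced to $\tr(Xc'Yc'')$. This is the trace of the operator $a\mapsto XaY$ on $\cA$, which equals $\sum_\mu\tr(x_\mu X)\tr(x^\mu Y)$ by \eqref{cardy}. All signs are determined by the Koszul rule, so the result is universal.
\end{proof}

A K3 surface $S$ provides an instance of Situation~\ref{sit}, namely $\cC=\Db(S)$ and $M=S^{[n]}$ with the family of ideal sheaves.

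\begin{theorem}[Main Theorem~\ref{main2}]\label{universal}
There is an isomorphism of bigraded algebras $\Ho^*(M,\CC)\simeq\Ho^*(S^{[n]},\CC)$ which respects the classes $g_k(x)$, the class of a point, the Chern classes and $\ch(K)$. Moreover $\sigma^n\tau^n\neq0$.
\end{theorem}

\begin{proof}
By \eqref{diag} and \eqref{chK}, the classes $g_k(x)$ generate the cohomology. Let $m$ be a monomial of bidegree $(2n,2n)$. Then $m$ is a fixed multiple of $\sigma^n\Lambda^n(m)$. By Proposition~\ref{contraction}, $\Lambda^n(m)$ is a universal polynomial in the classes $g_0(x)$, hence a universal multiple of $\tau^n$. So $m$ is a universal multiple of $\sigma^n\tau^n$.

Restricting \eqref{diag} to $\{o\}\times M$ expresses the class of a point as a universal polynomial, and thus as a universal multiple of $\sigma^n\tau^n$. Therefore $\sigma^n\tau^n\neq0$, and the integral of every monomial is universal. By Poincar\'e duality, a polynomial in the generators vanishes if and only if its products with all monomials have integral zero. So the relations are the same on $M$ and on $S^{[n]}$. Finally, $\ch(K)$ is given by \eqref{chK}, and $\ch(T_M)=2-\Delta^*\ch(K)$ by \eqref{split}.
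\end{proof}

\begin{corollary}\label{numerics}
The variety $M$ is irreducible hyperk\"ahler, with $b_2=23$ and no odd Betti numbers. A positive rational multiple $q$ of its Beauville--Bogomolov form has the following properties.
\begin{enumerate}
\item For $y\in\Ho^2(M,\QQ)$ we have $\int e^y\td(M)=\binom{q(y)/2+n+1}{n}$.
\item If $q(y)=-2$, then $\int e^y\ch(\Omega)\td(M)=-20$.
\item We have $c_1(K)=0$, and the component of $\ch(K)$ in $\Ho^2\otimes\Ho^2$ is the dual form $q^{-1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The algebra of holomorphic forms is generated by $\sigma$, so $M$ is simply connected by \cite[Prop.~A.1]{HNW}. Transport the Beauville--Bogomolov form of $S^{[n]}$ to a form $q$ on $\Ho^2(M,\CC)$. It is a positive rational multiple of $\int y^{2n}\big/\int c_2y^{2n-2}$. By the Fujiki relations, the same is true of the Beauville--Bogomolov form of $M$.

It now suffices to treat $S^{[n]}$. There (i) is in \cite{EGL}, and (iii) says that the Mukai map $v^\perp\to\Ho^2(S^{[n]})$ is an isometry \cite{OG}. The integral in (ii) depends only on $q(y)$, so we may take for $y$ the class induced by a line bundle $\cL$ on $S$ of square $-2$. G\"ottsche's formula for twisted $\chi_y$-genera \cite{Got} gives
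\[
 \chi(\Omega_S\otimes\cL)\binom{\chi(\cL)+n-2}{n-1}-\chi(\cL^2)\binom{\chi(\cL)+n-3}{n-2}.
\]
Here $\chi(\cL)=1$, $\chi(\Omega_S\otimes\cL)=-22$ and $\chi(\cL^2)=-2$.
\end{proof}

\section{The lattice of a moduli space}

Theorem~\ref{universal} does not determine the integral cohomology. In this section we show that it nevertheless contains many classes of square $-2$.

\begin{passage}\label{xi}
Put $L=\Ho^2(M,\ZZ)$, and use $q$ to identify $\Ho_2(M,\ZZ)/\text{torsion}$ with $L^\vee\subset L_\QQ$. Classes of curves are always taken in $L^\vee$. By (M3) there is a topological line bundle $\cL$ of weight one on $\fM$. Let $\xi\in\frac1NL$ be its first Chern class, and set
\[
 L_0=\{\beta\in L^\vee\mid q(\xi,\beta)\in\ZZ\}.
\]
This is the kernel of evaluation on the class of $\fM$ in $\Ho^2(M,\mu_N)$. In particular, a morphism $\PP^1\to M$ with class in $L_0$ lifts to $\fM$.
\end{passage}

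\begin{proposition}
The lattice $(L,q)$ is integral and even, we have $L_0\subset L$, and $L_0$ contains a hyperbolic plane.
\end{proposition}

\begin{proof}
For $y\in L$ the number in Corollary~\ref{numerics}(i) is an integer by the index theorem. So the rational number $q(y)/2$ is a root of a monic integral polynomial, hence an integer.

The class $K\otimes(\cL\boxtimes\cL^{-1})$ descends to the topological K-theory of $M\times M$. Its Chern character has component $q^{-1}+N\xi\otimes\xi$ in $\Ho^2\otimes\Ho^2$. Representing $\beta,\beta'\in L^\vee$ by spheres and pulling back to $S^2\times S^2$, we obtain
\[
 q(\beta,\beta')+Nq(\xi,\beta)q(\xi,\beta')\in\ZZ .
\]
For $\beta\in L_0$ the second term is an integer, so $L_0\subset L$.

The group $L^\vee/L_0$ is cyclic. Hence so are $L/L_0$ and its dual $L_0^\vee/L^\vee$. Thus $L_0$ is an even lattice of signature $(3,20)$ whose discriminant group is generated by two elements. It contains a hyperbolic plane by \cite[Cor.~1.13.5]{Nik}.
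\end{proof}

\begin{lemma}\label{roots}
Let $h\in L$ satisfy $q(h)>0$. There is an integer $I>0$ and there are classes $\delta\in L_0$, with $d=q(h,\delta)$ arbitrarily large, such that $q(\delta)=-2$, $q(\delta,L)=\ZZ$, and
\[
 L^\vee\cap(\QQ h+\QQ\delta)\subset\tfrac1I(\ZZ h+\ZZ\delta).
\]
\end{lemma}

\begin{proof}
Let $e,f\in L_0$ be isotropic with $q(e,f)=1$. For $x\in L_0$ orthogonal to both, put
\[
 \delta_k=f-e+kx-\tfrac12k^2q(x)\,e .
\]
Then $q(\delta_k)=-2$ and $q(\delta_k,e)=1$. If $q(e,h)\neq0$, choose $x$ with $q(x)\neq0$. Otherwise $h\notin\QQ e+\QQ f$, and we choose $x$ with $q(x,h)\neq0$. In both cases $q(h,\delta_k)$ is a nonconstant polynomial in $k$.

The coordinates of $h\wedge\delta_k$ in $\bigwedge^2L^\vee$ are integral polynomials in $k$. At a common complex zero we would have $\delta_k=ch$ with $c\,q(e,h)=1$, so $c$ would be real and $q(\delta_k)>0$. Hence there is no common zero, and the greatest common divisor of their values divides a fixed integer $I$. Take $\delta=\pm\delta_k$ for large $k$.
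\end{proof}

\section{Deforming the category with its moduli space}

We now prove Theorem~\ref{main3}. Let $\Psi\colon\Perf(M,\alpha^{-1})\to\cC$ be the functor with kernel $\cE$. Since the canonical bundle of $M$ is trivial, its adjoints are
\[
 \Psi^L(F)=\RHom(\cE,F)[2],\qquad\Psi^R(F)=\RHom(\cE,F)[2n],
\]
and the kernel of $\Psi^R\Psi$ is $K[2n]$.

\begin{proposition}\label{counit}
The counit $\Psi\Psi^R\to\id_\cC$ has a section. In particular, the image of $\Psi$ generates $\cC$ up to direct summands.
\end{proposition}

\begin{proof}
Multiplication by $\tau^{n-1}$ defines a morphism $\Psi^L\to\Psi^R$. The composition
\[
 \id\to\Psi\Psi^L\to\Psi\Psi^R\to\id
\]
is a scalar $s\in\HH^0=\CC$, and we have to show that $s\neq0$. Choose $w\in\Ext^2(E_o,E_o)$ with $\tr(w)=1$. The left adjunction is obtained from the right one by Serre duality. So $s=\tr(ws)$ is the Serre trace on $M$ of $\Psi^R(w)\circ\tau^{n-1}$. By \eqref{cardy}, the trace of $w$ on $\RHom(\cE,E_o)$ is $\tau$. Hence $s$ is a nonzero multiple of $\int\sigma^n\tau^n$.
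\end{proof}

\begin{lemma}\label{HA}
The cohomology $\Ho^*(M,\cA)$ lies in even degrees, and $\HH^2\oplus\Ho^2(M,\cO)\to\Ho^2(M,\cA)$ is surjective.
\end{lemma}

\begin{proof}
Use \eqref{split} and $T_M\simeq\Omega$. The first claim holds because $M$ has no odd Betti numbers. For the second, $z$ spans the last summand. If $x\in z^\perp$, the component of $x$ in $\Ho^1(T_M)$ corresponds to $g_1(x)\in\Ho^1(\Omega)$. These classes span $\Ho^1(\Omega)$, since the $g_k(x)$ generate the cohomology and $g_1(z)=0$.
\end{proof}

\begin{theorem}[Main Theorem~\ref{main3}]\label{deform}
Let $h$ be ample on $M$. There is a smooth and proper family of noncommutative K3 surfaces $\cC_t$ over an irreducible variety $T$, with a family of polarized moduli spaces $(M_t,h)$ and of gerbes $\fM_t$, which contains the given data and whose period map to the period space of $(M,h)$ is dominant.
\end{theorem}

\begin{proof}
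Let $R$ be the universal deformation ring of $(M,h)$, a power series ring, and let $M_R$ be the projective scheme over it. The $\mu_N$-gerbe extends to $M_R$. By Gabber's theorem \cite{dJ} it carries a nonzero vector bundle of weight $-1$. A suitable sum $G_R$ of twists of this bundle is a generator. So $\sA_R=\REnd(G_R)$ is a smooth and proper dg algebra over $R$.

Drop the subscript for closed fibers, and put $\sB=\REnd(\Psi G)$. This is a dg algebra under $\sA$, its underlying $\sA$-bimodule corresponds to $K[2n]$, and $\Perf(\sB)=\cC$ by Proposition~\ref{counit}.

\emph{Step 1: $\sB$ lifts to all orders as an algebra under $\sA_R$.}
Consider a small extension of Artinian quotients of $R$ with one-dimensional kernel. Let $\Omega_{\sB/\sA}$ be the fiber of the multiplication $\sB\otimes_\sA\sB\to\sB$. The obstruction to lifting lies in the second cohomology of the complex of derivations of $\sB$ relative to $\sA$, cf.\ \cite{Hin}, that is, in $\Ext^2_{\sB^e}(\Omega_{\sB/\sA},\sB)$. We have an exact sequence
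\[
 \HH^2(\sB)\to\HH^2(\sA,\sB)\to\Ext^2_{\sB^e}(\Omega_{\sB/\sA},\sB)\to\HH^3(\sB)=0,
\]
and $\HH^2(\sA,\sB)=\Hom(\Psi,\Psi[2])=\Ho^2(M,\cA)$. By Lemma~\ref{HA}, the obstruction is the inner derivation attached to some $\nu\in\Ho^2(M,\cO)$.

Forgetting the multiplication sends a derivation to its underlying bimodule map. It sends our obstruction to the obstruction to lifting the underlying twisted complex on $M\times M$. The latter is therefore $\pm(\mathrm{pr}_1^*\nu-\mathrm{pr}_2^*\nu)\id_K$, and its trace is $\pm N(\mathrm{pr}_1^*\nu-\mathrm{pr}_2^*\nu)$. This trace is the obstruction to lifting the determinant \cite{STV}. But $\det K$ descends to $M\times M$ and is trivial, and so are its deformations because $\Ho^1(\cO)=0$. Hence $\nu=0$.

\emph{Step 2: the limit is a family of noncommutative K3 surfaces.}
The homotopy limit $\sB_R$ of the lifts is an algebra under $\sA_R$. It is derived complete with finite-dimensional closed fiber, hence perfect over $R$.

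Let $X$ be a $\sB_R$-bimodule that is perfect over $R$. The complex $\RHom_{\sB_R^e}(\sB_R,X)$ is derived complete, and its formation commutes with passage to the closed fiber since $R$ is regular. That fiber is finite-dimensional because $\sB$ is smooth, so the complex is perfect over $R$. If the fiber has only even cohomology, then the cohomology over $R$ is free and every class lifts.

We apply this three times. For $X=\sB_R\otimes_{\sA_R}\sB_R$ the fiber is $\Hom^*(\id,\Psi\Psi^R)$, which is Serre dual to $\Ho^{4-*}(M,\cA)$. So the section of Proposition~\ref{counit} lifts, and $\sB_R$ is a direct summand of $X$. As $\sA_R$ is smooth, $X$ is a perfect bimodule. Hence $\sB_R$ is smooth. For $X$ the $R$-dual of $\sB_R$ we find that the Serre functor is $[2]$. For $X=\sB_R$ we find that Hochschild cohomology is free.

\emph{Step 3: spreading out.}
The morphism $\sA_R\to\sB_R$ defines a family $\cE_R$ extending $\cE$. A smooth and proper dg algebra is defined over a finitely generated subring \cite{Toe}. So all our data descend to $T=\Spec R'$ for a finitely generated subalgebra $R'\subset R$. Since $\Spec R\to T$ induces the universal deformation of $(M,h)$, the period map is dominant by local Torelli.

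It remains to shrink $T$ around the image of the closed point. The conditions on the Serre functor, on Hochschild cohomology, on negative Ext groups and on $\End(E_x)$ are open, and so is (M2). As in \ref{K}, the diagonal is then open and closed in the support of $\cH^2(K)$. The rest of this support is proper over $T$ and misses the given fiber, so we can remove its image. Condition (M3) is topological.
\end{proof}

\section{Objects attached to minimal rational curves}\label{sec:curves}

In this section we use bend-and-break to produce simple objects.

\begin{situation}\label{curve}
Fix an extremal ray of the closed cone of curves of $M$. Let $u\colon\PP^1\to M$ have minimal degree among the rational curves in this ray, and let $\beta$ be its class. Then $u$ is birational onto its image. By bend-and-break \cite[II.5]{Kol}, a deformation of $u$ that fixes two points with distinct images consists of reparametrizations of $u$.

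Choose an untwisted family $\cF$ over $\PP^1$ that induces $u$, and put
\[
 A_k=\RG(\PP^1,\cF(k))\in\cC .
\]
In coordinates $x,y$, Beilinson's resolution is a triangle
\begin{equation}\label{beilinson}
 A_{k-1}\otimes\cO(-1)\xrightarrow{\ xe_0+ye_1\ }A_k\otimes\cO\to\cF(k),
\end{equation}
where $e_0$ and $e_1$ are induced by multiplication with $-y$ and $x$.
\end{situation}

\begin{passage}\label{rho}
Let $K_u=\RHom(\mathrm{pr}_1^*\cF,\mathrm{pr}_2^*\cF)$ on $\PP^1\times\PP^1$, and let $\cH=\cH^1(K_u)$. Duality on the first factor gives
\begin{equation}\label{homAA}
 \RHom(A_k,A_l)=\RG(K_u(-k-2,l))[1].
\end{equation}
The sheaf $\cH^0(K_u)$ is torsion-free and generically zero, hence zero. Therefore
\[
 \Ext^{<0}(A_k,A_l)=0,\qquad\Hom(A_k,A_l)=\Ho^0(\cH(-k-2,l)).
\]
The vanishing holds for the same reason if $A_k$ and $A_l$ come from two different curves. Similarly, $\RHom(E_x,\cF)$ has no cohomology in degree zero and torsion cohomology in degree two. So
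\begin{equation}\label{ampl}
 \Ext^i(E_x,A_k)=0\quad\text{for }i\neq1,2\text{ and all }x\in M .
\end{equation}

Restriction to the diagonal $D\simeq\PP^1$ yields an exact sequence
\begin{equation}\label{restr}
 0\to\cO_D\to\cH(-D)\to\cH\xrightarrow{\ \rho\ }u^*T_M .
\end{equation}
The resulting composition $T_{\PP^1}=\cO_D(D)\to\cH\to u^*T_M$ measures the failure of the identity of $\cF$ to extend to the first neighborhood of $D$. So it is the Kodaira--Spencer map $du$.

By adjunction, the restriction to $D$ of $f\in\Hom(A_{k-1},A_k)$ is the composition
\[
 \cF(k)\to A_{k-1}(-1)[1]\xrightarrow{\ f\ }A_k(-1)[1]\to\cF(k-1)[1].
\]
Consequently, if we perturb the first arrow of \eqref{beilinson} by $mf$ for a linear form $m$, the induced first-order deformation of $u$ is $\pm m\rho(f)$.
\end{passage}

\begin{proposition}\label{simple}
In Situation~\ref{curve}:
\begin{enumerate}
\item the objects $A_k$ are simple, and $\Hom(A_k,A_{k-1})=0$;
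\item the map $\rho\colon\Hom(A_{k-1},A_k)\to\Ho^0(u^*T_M(-1))$ is injective.
\end{enumerate}
\end{proposition}

\begin{proof}
The sheaf $\cH$ is locally free outside $D$ and a finite set. It is contained in the cokernel of an injection of vector bundles, so it has no subsheaf of finite length. By \eqref{restr}, the part killed by an equation of $D$ is $T_{\PP^1}$. This part meets the image of $\cH(-D)$ trivially, because $du$ is injective. So the torsion of $\cH$ is exactly $T_{\PP^1}$. Writing $\cV$ for the torsion-free quotient, we have $\ker\rho\simeq\cV(-D)$.

Let $f\in\End(A_{k-1})=\Ho^0(\cH(-1,-1))$. We claim that $\rho(f)$ is a multiple of $du$. Choose the coordinates so that $u(0)\neq u(\infty)$, and consider the cone of
\[
 xe_0+ye_1(1+sf).
\]
For $s$ near zero this family lies in $M$ by \ref{spl}, and defines a deformation $u_s$ of $u$. It fixes $0$ and $\infty$, since $1+sf$ is invertible. So $u_s$ is a reparametrization of $u$, and its derivative is a multiple of $xy\,du$. By \ref{rho} the derivative is $\pm xy\rho(f)$, which proves the claim.

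Next we show that $\Ho^0(\cV(-1,-1))=0$. Otherwise choose a nonzero section whose order of vanishing at the generic point of $D$ is minimal. It lifts to a section $f$ of $\cH(-1,-1)$, since $\Ho^1(\cO_D)=0$. By the claim we can subtract a torsion section and assume $\rho(f)=0$. Then our section is the product of the equation of $D$ with a section of $\cV(-2,-2)$. Replacing this equation by another bilinear form lowers the order of vanishing, a contradiction.

It follows that $\cV(-2,-1)$ and $\cV(-1,-2)$ have no sections either. Hence $\End(A_k)=\Ho^0(\cO_D)=\CC$ and $\Hom(A_k,A_{k-1})=\Ho^0(\cO_{\PP^1}(-1))=0$. The kernel in (ii) is $\Ho^0(\cV(-1,-2))=0$.
\end{proof}

\begin{corollary}\label{bound}
We have $q(\beta)\geq-2-N/4$. If $\beta\in L_0$ and $\cF$ is pulled back from $\fM$, then
\[
 -q(\beta)=\chi(A_{-1},A_{-1})\leq2,\qquad\chi(E_x,A_{-1})=0 .
\]
\end{corollary}

\begin{proof}
On the pulled back gerbe, $\cF$ differs from $\cE$ by a line bundle of some degree $t\in\QQ$. By Corollary~\ref{numerics}(iii), \eqref{homAA} and Riemann--Roch,
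\[
 \chi(A_k,A_k)=-q(\beta)-N(k+1+t)^2,\qquad\chi(E_x,A_k)=-N(k+1+t).
\]
A simple object $A$ has $\chi(A,A)\leq2$. For the first assertion choose $k$ with $|k+1+t|\leq1/2$. In the second we have $t=0$.
\end{proof}

\section{A wall and a spherical object}\label{sec:wall}

We now find a rational curve to which the previous section applies. Its existence comes from the opposite signs of two Euler characteristics.

\begin{passage}[Verbitsky's vanishing theorem]\label{verb}
Let $\cL$ be a line bundle on an irreducible hyperk\"ahler manifold of dimension $2n$, and suppose that $q(c_1(\cL),\kappa)>0$ for some K\"ahler class $\kappa$. Then
\[
 \Ho^i(\cL)=\Ho^i(\Omega\otimes\cL)=0\quad\text{for }i>n .
\]
See \cite{Ver}. The proof there compares the Laplacians of $\bar\partial$ and of its quaternionic partner $\bar\partial_J$ on $(0,i)$-forms, and finds that they differ by a positive multiple of $i-n$. It uses only that the curvature of the bundle is a positive scalar multiple of the K\"ahler form plus an $\mathrm{SU}(2)$-invariant form. Since $\Omega$ has $\mathrm{SU}(2)$-invariant curvature, it applies to $\Omega\otimes\cL$ as well as to $\cL$.
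\end{passage}

\begin{lemma}\label{notample}
If $\delta\in\Pic(M)$ has $q(\delta)=-2$, then no ample class is orthogonal to $\delta$.
\end{lemma}

\begin{proof}
Otherwise there are K\"ahler classes on both sides of $\delta^\perp$. Let $\cL$ have class $\delta$. By \ref{verb} and Serre duality, both $\cL$ and $\Omega\otimes\cL$ have cohomology only in degree $n$. But their Euler characteristics are $1$ and $-20$ by Corollary~\ref{numerics}.
\end{proof}

\begin{proposition}\label{wall}
After replacing $(\cC,M)$ by another member of the family in Theorem~\ref{deform}, the variety $M$ has Picard number two, and an extremal ray is spanned by a rational curve of class $\delta\in L_0$ with $q(\delta)=-2$ and $q(\delta,L)=\ZZ$. This ray is contracted by a morphism $c\colon M\to\overline M$ to a projective variety.
\end{proposition}

\begin{proof}
The monodromy of the family preserves $h$ and $L_0$. Let $\Gamma\subset\mathrm O(L)$ be their common stabilizer, and consider the period map to the quotient of the period domain by $\Gamma$. It is algebraic on the smooth locus of $T$ by Borel's theorem, so its image contains a dense open set.

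The classes $\delta$ of Lemma~\ref{roots} define Noether--Lefschetz divisors in this quotient. Infinitely many of them are distinct, since the discriminants of their general Picard lattices grow with $d$. So, for $d$ as large as we like, we can pass to a fiber with $\Pic(M)_\QQ=\QQ h+\QQ\delta$.

The class $\lambda=2h+d\delta$ is orthogonal to $\delta$ and lies in the positive cone. It is not ample by Lemma~\ref{notample}. Let $\lambda'$ be the first non-ample class on the segment from $h$ to $\lambda$. Rational classes slightly beyond $\lambda'$ are big. Apply the cone and contraction theorems \cite[Thm.~3.7]{KM} to a small effective $\QQ$-divisor proportional to such a class. We find that the extremal ray orthogonal to $\lambda'$ is contractible and contains a rational curve. Let $\beta$ be the class of one of minimal degree.

Write $\beta=-ah+b\delta$ with $a,b\in\frac1I\ZZ$. From $q(\beta,\lambda)\leq0$ we get $a\geq0$, and from $q(\beta,h)>0$ we get $bd>a\,q(h)$. If $a>0$, then
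\[
 q(\beta)=a^2q(h)-2abd-2b^2<-abd\leq-d/I^2 ,
\]
which contradicts Corollary~\ref{bound} for large $d$. So $\beta=b\delta$. Here $b$ is a positive integer, because $\delta$ is primitive in $L^\vee$. Then $\beta\in L_0$, and Corollary~\ref{bound} gives $2b^2\leq2$.
\end{proof}

\begin{situation}\label{sitF}
From now on $M$ is as in Proposition~\ref{wall}. Every curve contracted by $c$ has class in $\ZZ_{>0}\,\delta$, so every rational curve $u$ of class $\delta$ is minimal. Lift $u$ to $\fM$ and put
\[
 F_u=A_{-1},\qquad B_u=A_{-2}[1].
\]
By Corollary~\ref{bound}, $F_u$ is spherical. In particular it is rigid, so its isomorphism class is locally constant in $u$. We fix one such object $F$ and consider only the curves $u$ with $F_u\simeq F$. Since these curves cannot break, they are parametrized by a proper space.

By \eqref{ampl}, Proposition~\ref{simple}(i) and Serre duality,
\begin{equation}\label{amplF}
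 \Ext^i(F,E_x)=\Ext^i(F,B_u)=0\quad\text{for }i\neq0,1 .
\end{equation}
For $e\in\Ext^1(B_u,F)$ let $F\to E_e\to B_u$ be the corresponding extension. By \eqref{beilinson}, the curve $u$ is given by the objects $E_e$ along a line in $\PP(\Ext^1(B_u,F))$, where $\PP$ denotes the space of lines. We have $\chi(F,E_x)=0$ and $\chi(F,B_u)=-2$.

The class $\eta=c_1(\RHom(F,\cE))\in\Pic(M)$ has degree $\chi(F,F)=2$ on $\delta$. So it is $c$-ample.
\end{situation}

\section{A moduli space of smaller dimension}\label{sec:descent}

In this last section we show that the objects $B_u$ form a moduli space, and prove Theorem~\ref{main}.

\begin{lemma}\label{allext}
For $B=B_u$ and every nonzero $e\in\Ext^1(B,F)$, the object $E_e$ lies in $M$.
\end{lemma}

\begin{proof}
Suppose not. Let $\Pi$ be the plane spanned by $[e]$ and the line $\ell$ that defines $u$. The family of extensions lies in $M$ over an open subset of $\Pi$ containing $\ell$. The complement of this subset is finite, and we get a rational map $g\colon\Pi\dashrightarrow M$.

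Assume first that $g$ extends over $[e]$. Then, \'etale locally, our family and $g^*\cE$ are isomorphic away from $[e]$. By \eqref{ampl} the groups $\Ext^*(E_x,E_e)$ lie in degrees $0,1,2$, and by duality so do the groups $\Ext^*(E_e,E_x)$. Thus the sheaves of morphisms between the two families are kernels of maps of vector bundles, hence reflexive. The isomorphism and its inverse extend over $[e]$, a contradiction.

So $[e]$ is a point of indeterminacy. Resolve $g$ by blowing up. The pullback of an ample class on $\overline M$ is nef and has degree zero on $\ell$, so it is numerically trivial by the Hodge index theorem. Hence every curve in the resolution has class in $\ZZ_{\geq0}\,\delta$. The total transform of a line through $[e]$ has class $\delta$, and it contains an exceptional curve that is not contracted. So the strict transform is contracted. Thus $g$ is constant on the lines through $[e]$, and its derivative in the direction $e$ vanishes along $\ell$. This means $\rho(e)=0$, contradicting Proposition~\ref{simple}(ii).
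\end{proof}

\begin{proposition}\label{M1}
The objects $B_u$ form an open subspace of $\Spl$ which is smooth and proper of dimension $2n-2$. Each connected component $M'$ satisfies \textup{(M1)}, \textup{(M2)} and \textup{(M3)}.
\end{proposition}

\begin{proof}
\emph{Openness.}
Let $\cB$ be a local universal family around $B_u$. By \eqref{amplF}, the complex $\RHom(\cB,F)$ is represented by a map of vector bundles in degrees $1,2$, and the kernel on each fiber has dimension at least two. So the space of pairs consisting of a point $B$ and a line in $\PP(\Ext^1(B,F))$ is proper and surjective over the base.

By Lemma~\ref{allext}, all lines over $B_u$ define curves of class $\delta$ in $M$. The same then holds for all lines over nearby points $B$. The family over such a line is an extension of $B\otimes\cO$ by $F\otimes\cO(1)$. So its objects $A_{-1}$ and $A_{-2}[1]$ are $F$ and $B$.

\emph{Condition \textup{(M1)}.}
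Let $B,B'$ be two of our objects. They are simple, and $\Ext^{<0}(B,B')=0$ by \ref{rho}. Let $f\colon B\to B'$ be nonzero, and choose a nonzero $e'\in\Ext^1(B',F)$. Since $\Ext^{-1}(F,B')=0$, the composition $E_e\to B\to B'$ is nonzero for every $e$.

If $e'f=0$, then $f$ lifts to $B\to E_{e'}$. For any $e\neq0$ the composition $E_e\to B\to E_{e'}$ is nonzero, hence invertible by (M1) for $M$. Then $E_e$ is a direct summand of the simple object $B$, which is absurd since $F\neq0$. So $e=e'f$ is nonzero, and $(\id_F,f)$ extends to a morphism of triangles. The middle arrow $E_e\to E_{e'}$ is nonzero, hence invertible. Therefore $f$ is invertible.

\emph{Properness.}
Two limits of the same family admit a nonzero morphism by semicontinuity, so our space is separated. It is the image of a proper space of curves, hence proper. It is smooth and satisfies (M2) by \ref{spl}. Its dimension is $2-\chi(B,B)=2n-2$.

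\emph{Condition \textup{(M3)}.}
Let $\pi\colon P\to M'$ be the proper space of pairs $(B,[e])$ with $[e]\in\PP(\Ext^1(B,F))$. Its fibers are projective spaces, and it maps to $M$ by Lemma~\ref{allext}. The tautological line bundle on $P$ is twisted by the Brauer class of $M'$, up to sign. Since $q(\delta,L)=\ZZ$, we can tensor it by a topological line bundle from $M$ so that it has degree zero on the fibers. As $\pi_*\ZZ=\ZZ$ and $\mathrm R^1\pi_*\ZZ=0$, the Leray sequence for the corresponding map of gerbes shows that it descends to a twisted topological line bundle on $M'$.
\end{proof}

So far $M'$ is only an algebraic space. To prove that it is projective we describe the curves contracted by $c$. Let $\Theta\subset M$ be the image of $P$.

\begin{passage}
For an object $Q$ and a subspace $U\subset\Ext^1(Q,F)$, let $F\otimes U^\vee\to Q_U\to Q$ be the corresponding extension. Since $\Ext^1(F,F)=0$, we have
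\begin{equation}\label{iterate}
 \Ext^1(Q_W,F)=\Ext^1(Q,F)/W,\qquad(Q_W)_{U/W}=Q_U\quad\text{for }W\subset U .
\end{equation}
\end{passage}

\begin{lemma}\label{grass}
Let $E\in\Theta$, let $l=\dim\Hom(F,E)$, and let $Q=\cone(F\otimes\Hom(F,E)\to E)$. Then $\Ext^1(Q,F)$ has dimension $2l$, and:
\begin{enumerate}
\item $Q_U\in\Theta$ for every $U$ of dimension $l$, and $Q_W\in M'$ for every $W$ of dimension $l-1$;
\item the image $G(E)\subset\Theta$ of $\Gr(l,2l)$ contains $E$ and has dimension $l^2$, and the sets $G(E)$ form a partition of $\Theta$;
\item every point $(B,[e])\in P$ over $G(E)$ has $B\simeq Q_W$ for some $W$ of dimension $l-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set of $[\varphi]\in\PP(\Hom(F,E))$ whose cone lies in $M'$ is open. It is also the image of the fiber of $P$ over $E$, hence closed and nonempty. So the cone of every nonzero $\varphi$ lies in $M'$.

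By \eqref{amplF} and $\chi(F,E)=0$, the space $\Ext^*(F,Q)$ is concentrated in degree one and has dimension $2l$. Hence $\Hom(F,Q_U)=U^\vee$ for all $U$. As $\Hom(E,F)=0$, we have $E=Q_U$ for some $U$ of dimension $l$.

Suppose that $Q_U\in\Theta$. The cones of the nonzero maps $F\to Q_U$ are the objects $Q_W$ for hyperplanes $W\subset U$, so these lie in $M'$. By \eqref{iterate}, $Q_{U'}\in\Theta$ for every $U'\supset W$ of dimension $l$. Any two subspaces of dimension $l$ are joined by a chain of such steps. This proves (i) and (iii).

The class $\eta$ pulls back to $\cO(2)$ on the Grassmannian, so its map to $M$ is finite. Finally, $Q$ is recovered from each $Q_U$ as the cone of the evaluation map, so the sets $G(E)$ are equal or disjoint.
\end{proof}

\begin{lemma}\label{fibers}
Every irreducible curve in $\Theta$ that is contracted by $c$ lies in one of the sets $G(E)$.
\end{lemma}

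\begin{proof}
Let $C$ be its normalization, and let $\cE_C$ be an untwisted family over $C$. The sheaf $\cV=\cH^0\RHom(F,\cE_C)$ is a vector bundle of some rank $l\geq1$. By \eqref{amplF} its fibers inject into $\Hom(F,E_p)$, with equality for general $p$. Put $\cQ=\cone(F\otimes\cV\to\cE_C)$.

The fibers of $\RHom(\cQ,F)$ lie in degrees $1,2$. Its first cohomology sheaf is a vector bundle $\cN$ of rank $2l$, whose fibers inject into $\Ext^1(\cQ_p,F)$. Its second cohomology sheaf is torsion, say of length $r\geq0$.

Let $X=\Gr(l,\cN)\to C$, with tautological subbundle $\cU$. By Lemma~\ref{grass} and \eqref{iterate}, the universal extension of $\cQ$ by $F\otimes\cU^\vee$ lies in $M$ at every point of $X$, including those over special points of $C$. So we get a morphism $g\colon X\to M$. The subbundle $\cV^\vee\subset\cN$ defines a section on which $g$ is the given curve. Both this section and the fibers are contracted by $c\circ g$, so $g(X)$ lies in a fiber of $c$. In particular $\eta$ is ample on $g(X)$.

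Let $\phi$ be the class of a fiber of $X\to C$. By Serre duality $\deg\RHom(F,\cQ)=\deg\cN-r$, so
\[
 g^*\eta=\bigl(2c_1(\cU^\vee)+c_1(\cN)\bigr)-r\phi .
\]
The top self-intersection of the class in parentheses is a universal multiple of $\deg\cN$. It does not change when $\cN$ is tensored by a line bundle, so it is zero. That class is ample on the fibers, and therefore $(g^*\eta)^{l^2+1}\leq0$. Hence $g$ is not generically finite. Its image then has dimension $l^2$ and equals the image $G(E_p)$ of a general fiber.
\end{proof}

\begin{proposition}\label{projective}
The space $M'$ is projective.
\end{proposition}

\begin{proof}
The composition $P\to M\to\overline M$ is constant on the fibers of $\pi$. Since $M'$ is smooth, it descends to a morphism $c'\colon M'\to\overline M$.

Let $Z$ be an irreducible component of a fiber of $c'$. The image of $\pi^{-1}(Z)$ in $\Theta$ is closed, connected and contracted by $c$. By Lemma~\ref{fibers} it lies in a single set $G(E)$. By Lemma~\ref{grass}, $Z$ then lies in the image of the morphism $\Gr(l-1,2l)\to M'$, $W\mapsto Q_W$.

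Let $\cB$ be the twisted universal family on $M'$, and consider
\[
 \zeta=\det\RHom(F,\cB)^{\otimes(n-1)}\otimes\det\RHom(E_o,\cB)^{-1}.
\]
Its weight is $(n-1)\chi(F,B)-\chi(E_o,B)=0$, so it is a line bundle on $M'$. Since $\chi(F,F)=2$ and $\chi(E_o,F)=0$, it pulls back to the ample bundle $\cO(2n-2)$ on $\Gr(l-1,2l)$. So $\zeta$ is ample on every fiber of $c'$. It is therefore $c'$-ample, and $M'$ is projective because $\overline M$ is.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We argue by induction on the dimension $2n$ of the moduli space. The case $n=1$ is Proposition~\ref{surface}. For $n\geq2$, Theorem~\ref{deform} and Proposition~\ref{wall} show that $\cC$ is deformation equivalent to a noncommutative K3 surface as in Situation~\ref{sitF}. By Propositions~\ref{M1} and~\ref{projective}, the latter has a moduli space of dimension $2n-2$.
\end{proof}

\end{document}
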